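\documentclass[reqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbf E\,}
\newcommand{\Pb}{\mathbf P}
\newcommand{\Rd}{\mathbf R^d}
\newcommand{\Ad}{\mathcal A_d}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\newcommand{\e}{\varepsilon}
\newcommand{\wt}{\widetilde}

\title{Multidimensional strong approximation\\ without smoothness or non-degeneracy assumptions\\ and its optimal dependence on the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract:} Estimates of Koml\'os--Major--Tusn\'ady and Sakhanenko type are proved for independent random vectors with distributions in Zaitsev's class $\Ad(\tau)$. The parameter $\tau>0$ and the covariance operators are arbitrary, and no smoothness is assumed. For unit covariances, $n$ partial sums are approximated in the Euclidean norm with an error of order $\tau(d\sqrt{\log n}+\log n)$, and this order is shown to be optimal. In particular, one can achieve
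$$
\limsup_{n\to\infty}\frac1{\log n}\Bigl|\sum_{k=1}^nX_k-\sum_{k=1}^nY_k\Bigr|\le c\,\tau\qquad\text{a.s.}
$$
with Gaussian $Y_k$ and a constant $c$ that does not depend on the dimension.

\medskip\hrule

\section{Introduction}

We study how closely the partial sums of independent random vectors with finite exponential moments can be approximated by Gaussian sums. The known multidimensional versions of the theorem of Koml\'os, Major and Tusn\'ady (KMT) impose conditions on the covariances and lose a large power of the dimension. To reflect the closeness of the summands to Gaussian vectors, they also require smoothness. We remove both kinds of conditions and, for unit covariances, find the true dependence on the dimension.

The Euclidean norm in $\Rd$ and $\mathbf C^d$ is denoted by $|\cdot|$, the operator norm by $\|\cdot\|$, and the $L^p$-norm of a random variable or vector by $\|\cdot\|_p$. For complex vectors, $z\cdot w=\sum z_jw_j$. We put $\log^*b=\max\{1,\log b\}$. The letters $c,c',c_1,\dots$ stand for absolute positive constants, and $a\ll b$ means $a\le c\,b$.

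Following Zaitsev (1986), a distribution $F$ with covariance operator $D$ belongs to $\Ad(\tau)$ if $\varphi(z)=\log\int e^{z\cdot x}F\{dx\}$ is defined and analytic for $z\in\mathbf C^d$, $\tau|z|<1$, and satisfies there
$$
|\varphi'''(z)(u,v,v)|\le\tau\,|u|\,\ip{Dv}v,\qquad u,v\in\Rd .
$$
This class is closed under convolution and contains all Gaussian laws. Every law with exponential moments near the origin belongs to it for some $\tau$. Polarization gives
\begin{equation}\label{pol}
|\varphi'''(z)(u,v,w)|\le3\tau\,|u|\,|D^{1/2}v|\,|D^{1/2}w|,\qquad u,v,w\in\mathbf C^d,
\end{equation}
and the factor $3$ may be omitted for real vectors. If $F$ is centered, Taylor's formula gives
\begin{equation}\label{tay}
\varphi(h)\le\ip{Dh}h,\qquad \operatorname{Re}\varphi(ih)\le-\ip{Dh}h/3,\qquad h\in\Rd,\ \ \tau|h|<1 .
\end{equation}

Throughout, $\tau>0$, and $\xi_1,\dots,\xi_n$ are centered vectors with distributions in $\Ad(\tau)$ and covariance operators $D_1,\dots,D_n$. A \emph{construction} is a realization, on one probability space, of independent vectors $X_k$ distributed as $\xi_k$ and of independent centered Gaussian vectors $Y_k$ with $\cov Y_k=D_k$. Its error is
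$$
\Delta=\max_{1\le r\le n}\Bigl|\sum_{k=1}^r(X_k-Y_k)\Bigr|.
$$
We write $\Delta_\infty$ for the same quantity in the maximum norm. Let $B^2=\|D_1+\dots+D_n\|$, let $\sigma^2\ge0$ be the least of the eigenvalues of $D_1,\dots,D_n$, and put
$$
J=\log^*\frac B{\max\{\tau,\sigma\}}\quad\text{if }n\ge2,\qquad J=1\quad\text{if }n=1 .
$$
If all $D_k$ equal the identity operator $I$, then $J\le\log^*n$.

For $d=1$, the logarithmic rate is due to KMT (1975--76). Sakhanenko (1984) proved $\E e^{c\Delta/\tau}\le1+B/\tau$ for summands from a subclass of $\mathcal A_1(\tau)$. Einmahl (1989) carried the KMT scheme over to $\Rd$. For $D_k=I$ and $\tau\ge1$, Zaitsev (1998) obtained an error of order $\tau d^{23/4+\alpha}\log^*d\,\log^*(n/\tau^2)$, with any $\alpha>0$. Zaitsev (2000--01) admitted different covariances, at the price of a higher power of $d$, provided that the sequence splits into blocks with covariances comparable to $I$. Both results are quoted in Zaitsev (2002), where it is asked whether such a covariance condition is necessary.

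G\"otze and Zaitsev (2014) considered $D_k=I$ and $\tau\le c\,d^{-3/2}$. Their Assertion~A is the inequality
\begin{equation}\label{GZ}
\E\exp\bigl(c\,\Delta_\infty/(\tau d^{3/2})\bigr)\le\exp\bigl(c'\log^*d\,\log^*n\bigr).
\end{equation}
They proved it under integrability conditions on the characteristic functions of conjugate distributions, and asked whether these conditions are needed. For $n=1$, Zaitsev (1986) obtained Prokhorov-type bounds on the scale $\tau d^2$. Zaitsev (2025) found a construction with $\E e^{c\Delta/\tau}\le2$ for $n=d=1$ and raised the problem of extending it to $\Rd$. Other high-dimensional estimates for partial sums, such as those of Mies and Steland (2023), grow as a power of $n$.

Our first theorem settles these three questions.

\begin{theorem}\label{T1}
For arbitrary $\tau>0$ and $D_1,\dots,D_n$ there is a construction such that
\begin{equation}\label{t1a}
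\Pb\Bigl\{\Delta>c\,\tau\bigl(\sqrt{dJ(d+J+x)}+x\bigr)\Bigr\}\le e^{-x},\qquad x\ge0,
\end{equation}
and
\begin{equation}\label{t1b}
\E\exp(c'\Delta/\tau)\le e^{dJ},\qquad \E\exp\bigl(c'\Delta_\infty/(\tau\sqrt d\,)\bigr)\le d\,e^{J}.
\end{equation}
\end{theorem}

Since $e^{dJ}\le(e+B/\tau)^d$, the first bound in \eqref{t1b} is a $d$-dimensional Sakhanenko inequality with no condition on the covariances. For $n=1$ it yields $\E e^{c\Delta/(\tau d)}\le2$. The second bound implies \eqref{GZ} for all $\tau$, without smoothness, and with $d^{1/2}$ in place of $d^{3/2}$.

The error in \eqref{t1a} has order $\tau(d\sqrt J+\sqrt d\,J)$. For unit covariances the dimension can be removed from the second term, and no further improvement is possible.

\begin{theorem}\label{T2}
If $D_1=\dots=D_n=I$, then for every $\tau>0$ there is a construction such that
$$
\Pb\bigl\{\Delta>c\,\tau\bigl(d\sqrt{J+x}+J+x\bigr)\bigr\}\le e^{-x},\qquad x\ge0 .
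$$
\end{theorem}

\begin{theorem}\label{T3}
There is an absolute constant $n_0$ with the following property. For $n\ge n_0$, $d\ge1$ and $0<\tau\le d^{-1/2}$, the class $\Ad(\tau)$ contains a centered law with covariance $I$ such that every construction for $n$ summands with this law satisfies
$$
\|\Delta\|_3\ge c\,\tau\bigl(d\sqrt{\log n}+\log n\bigr).
$$
\end{theorem}

\begin{theorem}\label{T4}
For an infinite sequence $\xi_1,\xi_2,\dots$ with $D_k=I$ there is a construction such that
\begin{equation}\label{t4}
\limsup_{n\to\infty}\frac1{\log n}\Bigl|\sum_{k=1}^n(X_k-Y_k)\Bigr|\le c\,\tau\qquad\text{a.s.}
\end{equation}
For every $d$ and $\tau\le1$ there is such a sequence, with identical distributions, for which the left-hand side is a.s.\ at least $c'\tau$ in every construction.
\end{theorem}

The earlier bounds in \eqref{t4} contained the extra factor $d^{23/4+\alpha}\log^*d$, or $d^{3/2}\log^*d$ for smooth laws and the maximum norm. That the order $\log n$ cannot be lowered goes back to B\'artfai (1966).

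\begin{remark}\rm
By Theorem~\ref{T3}, the order in Theorem~\ref{T1} is optimal for $J\le d$ and is within a factor $\sqrt d$ of optimal for $J>d$. We have not proved Theorem~\ref{T2} for arbitrary covariances, and we do not claim that the bound for $\Delta_\infty$ is optimal.
\end{remark}

Instead of the quantile transforms of KMT we use the stochastic localization of Eldan (2013), in the form described by El Alaoui and Montanari (2022). It was applied to Gaussian couplings of a single sum by Eldan, Mikulincer and Zhai (2020). Here each summand is observed through a Brownian motion built from the preceding summands. The error is split into a forward and a backward martingale, an idea of Lyons and Zheng (1988). The covariance estimate in Lemma~\ref{L31} is modeled on Helffer and Sj\"ostrand (1994). For Theorem~\ref{T2} we solve a Gaussian divergence equation, as in the polynomial perturbation method of Davie (2014). The solution is chosen so that new errors are almost orthogonal to the accumulated error, a device familiar from discrepancy theory (see Bansal, Dadush and Garg (2019)).

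Section~\ref{s2} states the main estimate, Theorem~\ref{T21}, and describes the construction. The estimate is proved in Section~\ref{s3}. Theorems~\ref{T1}--\ref{T4} are proved in Section~\ref{s4}.

\section{The main result}\label{s2}

\begin{theorem}\label{T21}
There is a construction such that, for every unit vector $u$ and every $x\ge0$,
$$
\Pb\Bigl\{\max_{1\le r\le n}\Bigl|\sum_{k=1}^r\ip u{X_k-Y_k}\Bigr|>c\,\tau\sqrt{z(dJ+z)}\Bigr\}\le e^{-x},\qquad z=J+\log d+x .
$$
\end{theorem}

After reversing the order of the summands, we may work with the tail sums
$$
S^l=\sum_{k>l}X_k,\qquad T^l=\sum_{k>l}Y_k,\qquad 0\le l\le n .
$$

\noindent{\bf The localization scheme.} For $t\ge0$ put
$$
C_k(t)=(I+tD_k)^{-1},\qquad G_k(t)=D_kC_k(t),\qquad R_k(t)=(I-C_k(t)^2)^{1/2}.
$$
Then $tG_k=I-C_k\le R_k^2$ and $C_k'=-G_kC_k$. Let $X_1,\dots,X_n$, $Z_0$, $V_1,\dots,V_n$ be independent, where $Z_0$ and the $V_k$ are standard Brownian motions in $\Rd$. Suppose that a Brownian motion $Z_{k-1}$, independent of $X_k$, has been defined. Put
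$$
\theta_k(t)=tX_k+Z_{k-1}(t),\qquad h_k(t)=C_k(t)\theta_k(t).
$$
Let $a_k(t)$ and $\Gamma_k(t)$ be the conditional mean and covariance of $X_k$ given $\theta_k(s)$, $s\le t$. We use three standard facts about this filtering problem (see the papers on localization cited above). The quantities $a_k(t)$ and $\Gamma_k(t)$ depend only on $t$ and $\theta_k(t)$. The process $W_k(t)=\theta_k(t)-\int_0^ta_k\,ds$ is a Brownian motion in the filtration of $\theta_k$. Finally, $a_k(t)=\int_0^t\Gamma_k\,dW_k$. Now define processes starting at zero by
\begin{equation}\label{rot}
dZ_k=C_k\,dW_k+R_k\,dV_k,\qquad dO_k=R_k\,dW_k-C_k\,dV_k .
\end{equation}
This transformation is orthogonal. By induction, $Z_k,O_1,\dots,O_k$ are independent Brownian motions, and they are independent of $(X_m,V_m)_{m>k}$.

Run the same scheme with Gaussian vectors $Y_k$ in place of $X_k$. We mark the objects of this run by a tilde, and write $g_k=\wt h_k$. Here $\wt a_k=D_kg_k$ and $\wt\Gamma_k=G_k$. The output $(Z_n,O_1,\dots,O_n)$ has the same law in the two runs. By the gluing lemma, \emph{we can realize both runs on one probability space so that their outputs coincide}. This is our construction.

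\begin{lemma}\label{L21}
For $t>0$ and $0\le l\le n$,
\begin{equation}\label{id}
S^l-T^l=M_l(t)-\bigl(Z_l(t)-\wt Z_l(t)\bigr)/t,
\end{equation}
where
$$
M_l(t)=\sum_{k>l}\int_0^t\Bigl(1-\frac st\Bigr)C_{l+1}(s)\cdots C_{k-1}(s)\bigl(\Gamma_k(s)-G_k(s)\bigr)\,dW_k(s).
$$
\end{lemma}

\begin{proof}
Put $U_k(s)=(1-s/t)C_{l+1}(s)\cdots C_k(s)$ for $k\ge l$, so that $U_k(0)=I$ and $U_k(t)=0$. Since $dZ_{k-1}=dW_k-(X_k-a_k)\,ds$, integration by parts gives
$$
X_k-\int_0^tU_{k-1}'\,dZ_{k-1}=\int_0^t(U_{k-1}\Gamma_k-U_{k-1}')\,dW_k .
$$
We have $dW_k=C_k\,dZ_k+R_k\,dO_k$ and $(U_{k-1}G_k-U_{k-1}')C_k=-U_k'$. So the right-hand side equals
$$
-\int_0^tU_k'\,dZ_k+\int_0^t(U_{k-1}G_k-U_{k-1}')R_k\,dO_k+\int_0^tU_{k-1}(\Gamma_k-G_k)\,dW_k .
$$
Summation over $k>l$ shows that $S^l+Z_l(t)/t-M_l(t)$ is a Wiener integral of the output, with an integrand determined by $D_1,\dots,D_n$. The same calculation shows that this integral equals $T^l+\wt Z_l(t)/t$.
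\end{proof}

The processes $W_k$ are strongly dependent. The next lemma nevertheless allows us to sum stochastic integrals over $k$.

\begin{lemma}\label{L22}
Let $f_k(t)\in\Rd$ be measurable functions of $(t,\theta_k(t))$ with $Q=\sum_k\int_0^\infty|f_k|^2dt<\infty$ a.s. Put $M=\sum_k\int_0^\infty\ip{R_kf_k}{dW_k}$. Then
$$
\E\exp(\lambda M-2\lambda^2Q)\le1\qquad\text{for all real }\lambda .
$$
\end{lemma}

\begin{proof}
By \eqref{rot}, $M=M^++M^-$, where
$$
M^+=\sum_k\int\ip{C_kf_k}{dV_k},\qquad M^-=\sum_k\int\ip{f_k}{dO_k}.
$$
By the Cauchy--Schwarz inequality it suffices to show that $\E\exp(\lambda M^\pm-\lambda^2Q/2)\le1$ for all $\lambda$.

The process $V_k$ is independent of $(\theta_1,\dots,\theta_k,V_1,\dots,V_{k-1})$. So for $M^+$ we can remove the terms one at a time by conditioning, in the order $k=n,\dots,1$.

For $M^-$, let $\mathcal B_k$ be the $\sigma$-field generated by the whole path $Z_k$ and by $(X_m,V_m)_{m>k}$. The terms with indices $m>k$ are $\mathcal B_k$-measurable. The pair $(Z_k,O_k)$ is a $2d$-dimensional Brownian motion in the filtration of $(\theta_k,V_k)$. Hence $O_k$ remains a Brownian motion when this filtration is enlarged by $\mathcal B_k$, and $f_k$ remains adapted. We can therefore remove the terms in the order $k=1,\dots,n$.
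\end{proof}

\section{Proof of Theorem \ref{T21}}\label{s3}

We use two standard facts. First, the unit sphere contains a set of at most $5^d$ points $u$ such that $|v|\le2\max_u\ip uv$ for all $v$. Hence, for random vectors $v_l$ and $p\ge d+\log n$,
\begin{equation}\label{net}
\bigl\|\max_{0\le l\le n}|v_l|\,\bigr\|_p\ll\sup_{l,\,|u|=1}\|\ip u{v_l}\|_p .
\end{equation}
Second, if $\beta$ is a symmetric Hilbert--Schmidt operator and $\eta_j$ are independent standard normal variables, then
\begin{equation}\label{HW}
\Bigl\|\sum_{i,j}\beta_{ij}(\eta_i\eta_j-\delta_{ij})\Bigr\|_p\ll\sqrt p\,\|\beta\|_{\rm HS}+p\,\|\beta\|,\qquad p\ge1 .
\end{equation}
For a symmetric trilinear form $A$ on $\Rd$, we write $A(a)$ for the operator and $A(a,b)$ for the vector obtained by fixing one or two arguments.

\begin{lemma}\label{L31}
There are absolute constants $c_1,c_2,c_3$ with the following property. Let $X$ be centered, with law in $\Ad(\tau)$ and covariance $D$, and let $A=\varphi'''(0)$. Let $\theta=tX+\sqrt t\,N$, where $N$ is standard Gaussian and independent of $X$. Put $C=(I+tD)^{-1}$, $G=DC$, $h=C\theta$ and $\Gamma=\cov(X\,|\,\theta)$. If $c_1d\le\rho^2\le c_2/(\tau^2t)$, then
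$$
\Gamma-G=\mathbf 1_\Omega\bigl(CA(h)C+H\bigr)+\mathcal E,
$$
where $\mathbf 1_\Omega$, $H$, $\mathcal E$ are measurable functions of $(t,\rho,\theta)$. On $\Omega$ we have $|h|\le\rho\sqrt t$ and
$$
|\ip{Ha}b|\ll\tau^2t\rho^2\,|G^{1/2}a|\,|G^{1/2}b|,\qquad a,b\in\Rd .
$$
Moreover,
$$
\E\bigl(\|\mathcal E\|^2+\mathbf 1_{\Omega^c}\|CA(h)C\|^2\bigr)\le t^{-2}e^{-c_3\rho^2}.
$$
\end{lemma}

\begin{proof}
We take $c_1$ large and $c_2$ small. Then factors $c^d$, powers of $\rho$, and the volume and surface area of the ball of radius $\rho$ are at most $e^{c\rho^2}$, with $c$ as small as we wish. Call a quantity \emph{negligible} if it is at most $e^{-c\rho^2}$ for some absolute $c>0$. Put
$$
\e=\tau\sqrt t,\qquad P=(tC)^{1/2},\qquad K=(I-C)^{1/2},\qquad y=PX+C^{1/2}N .
$$
Then $h=Py$ and $\e\rho\le\sqrt{c_2}$. We have $\log\E e^{\zeta\cdot y}=\zeta\cdot\zeta/2+\psi(\zeta)$, where $\psi$ and its derivatives of orders one and two vanish at zero. By \eqref{pol},
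\begin{equation}\label{psi}
|\psi'''(\zeta)(u,v,w)|\le3\e\,|u|\,|Kv|\,|Kw|,\qquad|\zeta|<1/\e .
\end{equation}
Let $q$ be the density of $y$. Differentiation under the integral sign gives
\begin{equation}\label{tw}
t(\Gamma-G)=C^{1/2}\bigl(I+\nabla^2\log q(y)\bigr)C^{1/2}.
\end{equation}

\emph{Step 1: removal of high frequencies.} Let $\chi$ be the characteristic function of $PX$, so that $\widehat q(\eta)=\chi(\eta)e^{-\ip{C\eta}\eta/2}$. If $|C^{1/2}\eta|<1/\e$, then $|\widehat q(\eta)|\le e^{-|\eta|^2/3}$ by \eqref{tay}. Put
$$
\mathcal I(s)=\int|\chi(\eta)|^2e^{-s\ip{C\eta}\eta}\,d\eta .
$$
If $X'$ is an independent copy of $X$, then $s^{d/2}\mathcal I(s)$ is a constant multiple of $\E\exp(-t|X-X'|^2/4s)$, which increases with $s$. Therefore
$$
\mathcal I(1)\le c^d+e^{-1/(2\e^2)}\mathcal I(1/2),\qquad\mathcal I(1/2)\le2^{d/2}\mathcal I(1).
$$
Hence $\mathcal I(1)\le\mathcal I(1/2)\le c^d$. Considering separately the regions $|C^{1/2}\eta|<1/\e$ and $|C^{1/2}\eta|\ge1/\e$, we see that $\int_{|\eta|>\rho}(1+|C^{1/2}\eta|)^4|\widehat q(\eta)|^2d\eta$ is negligible.

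Let $q_0$ be the inverse Fourier transform of $\widehat q\,\mathbf 1_{\{|\eta|\le\rho\}}$, and put
$$
\omega=|q-q_0|+|C^{1/2}\nabla(q-q_0)|+\|C^{1/2}\nabla^2(q-q_0)C^{1/2}\| .
$$
By Plancherel's theorem, $\int\omega^2\le e^{-2\alpha\rho^2}$ with an absolute $\alpha\in(0,1/10)$. Define
$$
\Omega=\bigl\{|y|\le\rho,\ \ q(y)\ge e^{-\alpha\rho^2/4},\ \ \omega(y)\le e^{-\alpha\rho^2/2}\bigr\}.
$$
The probability of $\Omega^c$ is negligible. For the first condition, use $\E e^{\lambda\ip uy}\le e^{\lambda^2}$ with $|u|=1$, $\lambda=\rho/4$, and a net. For the second, use the bound on the volume of the ball. The third fails on a set of Lebesgue measure at most $e^{-\alpha\rho^2}$, while $\int q^2\le c^d$.

On $\Omega^c$ we put $\mathcal E=\Gamma-G$. We have $t\Gamma\le\E(NN^\top|\,\theta)$, $tG\le I$ and $t\|CA(h)C\|\le\e|y|$. So the required moment bounds on $\Omega^c$ follow from the Cauchy--Schwarz inequality.

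\emph{Step 2: bounds for a complex average.} Fix $y$ satisfying the conditions of $\Omega$. For holomorphic $F,F_1$ put
$$
[F]=\frac1{(2\pi)^dq_0(y)}\int_{|\eta|\le\rho}F(i\eta)\,\widehat q(\eta)\,e^{-i\ip\eta y}d\eta,\qquad\{F,F_1\}=[FF_1]-[F][F_1].
$$
Since $q_0(y)\ge e^{-\alpha\rho^2/4}/2$, we have $|[F]|\le e^{\rho^2/2}\sup_{|\zeta|\le\rho}|F|$. For a holomorphic vector field $U$, the divergence theorem gives
\begin{equation}\label{ward}
\bigl|[\dv U+U\cdot(\zeta+\nabla\psi-y)]\bigr|\le e^{-\rho^2/5}\sup_{|\zeta|\le\rho}|U| .
\end{equation}
Put $r=20\rho$. We shall prove that, with suprema over $|\zeta|\le2r$,
\begin{equation}\label{avg}
|[F]|\le4\sup|F|,\qquad|\{F,F_1\}|\ll\sup|\nabla F|\,\sup|\nabla F_1| .
\end{equation}

Let $\mathcal P_m$ be the set of homogeneous polynomials of degree $m$ bounded by $1$ on the unit ball of $\mathbf C^d$. For $F\in\mathcal P_m$, Cauchy's inequalities give
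$$
|\nabla F|\le em,\qquad|\dv\nabla F|\le18m(m+d)
$$
on that ball. For the second bound, use in the $j$-th variable the circle of radius $1/(m|\zeta_j|+\sqrt m)$, on which $|F|\le e^{3/2}$.

Put $\mathcal DF=\dv\nabla F+\nabla F\cdot(\zeta+\nabla\psi-y)$. Suppose that a linear functional $\ell$ and a number $\beta$ satisfy
$$
|\ell(1)|\le\beta,\qquad|\ell(F)|\le\beta e^{\rho^2}\sup_{|\zeta|\le\rho}|F|\ \ \text{for all }F,
$$
$$
|\ell(\mathcal DF)|\le\beta mr^m\ \ \text{for }F\in\mathcal P_m,\ m\ge1 .
$$
We claim that
\begin{equation}\label{claim}
|\ell(F)|\le2\beta r^m,\qquad F\in\mathcal P_m,\quad m\ge0 .
\end{equation}
Let $\mu_m=r^{-m}\sup_{\mathcal P_m}|\ell|$ and $\mu=\sup_m\mu_m$. Then $\mu<\infty$, and $\mu_m\le\beta$ for $m=0$ and for $m>\rho^2$. Let $1\le m\le\rho^2$. For $F\in\mathcal P_m$ we have $\zeta\cdot\nabla F=mF$. By \eqref{psi}, the homogeneous part of $\nabla\psi$ of degree $j\ge2$ is at most $\frac32\e^{j-1}$ on the unit ball. Hence
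$$
\mu_m\le\beta+\mu\Bigl(\frac{18(m+d)}{r^2}+\frac{e\rho}r+\frac{3e}2\sum_{j\ge2}(\e r)^{j-1}\Bigr)\le\beta+\frac\mu2 .
$$
This proves \eqref{claim}. Expanding $F$ in homogeneous polynomials, we also get $|\ell(F)|\le4\beta\sup_{|\zeta|\le2r}|F|$.

By \eqref{ward}, the claim applies to $\ell=[\,\cdot\,]$ with $\beta=1$. This gives the first bound in \eqref{avg}. For the second, assume that $F_1(0)=0$ and $\sup|\nabla F_1|\le1$, and take $\ell=\{\,\cdot\,,F_1\}$. For $F\in\mathcal P_m$, apply \eqref{ward} to $F_1\nabla F$ and to $\nabla F$. We obtain
$$
\ell(\mathcal DF)=-[\nabla F\cdot\nabla F_1]+O(mr^{m-1}).
$$
Expanding $\nabla F_1$ in homogeneous polynomials and using \eqref{claim} for $[\,\cdot\,]$, we get $|[\nabla F\cdot\nabla F_1]|\le4emr^{m-1}$. So all three hypotheses hold with $\beta=c/r$. Applying the conclusion to $F-F(0)$ completes the proof of \eqref{avg}.

\emph{Step 3: the expansion.} Let $a,b$ be real unit vectors, and let subscripts denote directional derivatives. In this step $\approx$ means equality up to a negligible error. By \eqref{ward},
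$$
[\zeta]\approx y-[\nabla\psi],\qquad\{a\cdot\zeta+\psi_a,F\}\approx-[F_a]\quad\text{for }F=b\cdot\zeta\text{ and }F=\psi_b .
$$
Consequently,
$$
\ip{(I+\nabla^2\log q_0)a}b=\ip ab+\{a\cdot\zeta,b\cdot\zeta\}\approx-\{\psi_a,b\cdot\zeta\}\approx[\psi_{ab}]+\{\psi_a,\psi_b\}.
$$
By \eqref{psi}, \eqref{avg} and Cauchy's inequalities, each of
$$
\{\psi_a,\psi_b\},\qquad[\psi_{ab}-\psi'''(0)(\zeta,a,b)],\qquad\psi'''(0)([\nabla\psi],a,b)
$$
is $O(\e^2\rho^2|Ka|\,|Kb|)$. Thus
$$
I+\nabla^2\log q_0\approx PA(h)P+H_0,\qquad|\ip{H_0a}b|\ll\e^2\rho^2|Ka|\,|Kb|,
$$
and $H_0$ may be taken real. On $\Omega$ the ratio $\omega/q_0$ is negligible, and \eqref{avg} gives $|\nabla q_0|\ll\rho q_0$ and $\|\nabla^2q_0\|\ll\rho^2q_0$. So replacing $q$ by $q_0$ in \eqref{tw} causes a negligible error. Since $K^2=tG$, the lemma follows with $H=C^{1/2}H_0C^{1/2}/t$.
\end{proof}

\begin{lemma}\label{L32}
Let $w_k(t)\ge0$ be measurable, with $\sum_kw_k(t)\le1$. Regard $(g_k(t))$ as a Gaussian element of the Hilbert space with squared norm $\sum_k\int|g_k|^2w_k\,t^{-2}dt$. Its covariance operator has norm at most $4$ and trace at most $d\sum_k\int w_k\|C_k\|\,dt/t$.
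\end{lemma}

\begin{proof}
In the Gaussian run, $dg_k=C_k\,d\wt W_k$. Hence $\wt Z_k=g_k+\int R_k\,d\wt V_k$, while $g_{k+1}=C_{k+1}(\wt Z_k+tY_{k+1})$. Since $\int_0^tC_m^2\,ds=tC_m(t)$, it follows that
\begin{equation}\label{cov}
\E g_k(t)g_m(s)^\top=(s\wedge t)\,C_k(t)\cdots C_{m+1}(t)\,C_m(s\wedge t),\qquad k\ge m .
\end{equation}
This gives the bound for the trace. The kernel has norm at most $s\wedge t$, and $\int_0^\infty(s\wedge t)s^{1/2}s^{-2}ds=4t^{1/2}$. Schur's test gives the bound for the norm.
\end{proof}

Fix $x\ge0$. The following parameters enter only the estimates, not the construction:
$$
L=d+\log n+x,\qquad\rho_*^2=c_4L,\qquad t_*=\frac{c_2}{\tau^2\rho_*^2},\qquad\rho_t=\rho_*\Bigl(\frac{t_*}t\Bigr)^{1/8},
$$
where $c_4$ is large. We say that an inequality holds \emph{with high probability} if it fails with probability at most $ce^{-L}$. For $t\le t_*$, Lemma~\ref{L31} applies to $X_k$ with $\rho=\rho_t$. We attach the index $k$ to the objects it provides. Note that
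\begin{equation}\label{rho}
\tau^2\int_0^{t_*}\rho_t^4\,dt\ll L .
\end{equation}

For non-random vector functions $b_k$ with $|b_k|\le2$, write
$$
\sum_k\int_0^{t_*}\ip{b_k}{(\Gamma_k-G_k)\,dW_k}=M'(b)+M''(b),
$$
where $M''(b)$ is the contribution of the terms $\mathcal E_k$. By the It\^o isometry,
\begin{equation}\label{err}
\|M''(b)\|_2\le2n\Bigl(\int_0^{t_*}e^{-c_3\rho_s^2}s^{-2}ds\Bigr)^{1/2}\le\tau e^{-10L}.
\end{equation}
Put
$$
w_k=\ip{(I-C_k)b_k}{b_k},\qquad w_k'=\ip{(I-C_k)C_kb_k}{b_k}\le w_k .
$$
Since $sG_k\le R_k^2$, a vector $v$ with $|\ip va|\le\lambda|G_k^{1/2}a|$ for all $a$ has the form $R_kf$ with $|f|\le\lambda/\sqrt s$. By \eqref{pol} and Lemma~\ref{L31}, Lemma~\ref{L22} therefore applies to $M'(b)$, with
\begin{equation}\label{Q}
Q\ll\tau^2\int_0^{t_*}\sum_k\Bigl(w_k'\,\frac{|h_k|^2}{s^2}\,\mathbf 1_{\Omega_k}+w_k\tau^2\rho_s^4\Bigr)ds\ll\tau^2\int_0^{t_*}\sum_kw_k\,\rho_s^2\,\frac{ds}s .
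\end{equation}
If $b_{k+1}=C_kb_k$ for $k\ge j$, then $w_k\le|b_k|^2-|b_{k+1}|^2$, and so
\begin{equation}\label{tel}
\sum_{k\ge j}w_k\le|b_j|^2 .
\end{equation}

\begin{lemma}\label{L33}
Put $\delta(t)=\max_k|h_k(t)-g_k(t)|/t$. If all $D_k=I$, add $\max_k|a_k(t)-h_k(t)|$ to this expression. For $t\le t_*$ we have $\delta(t)\le\delta'(t)+\delta''(t)$, where
$$
\|\delta'(t)\|_{2L}\ll\tau\rho_t^2,\qquad\|\delta''(t)\|_2\ll\tau e^{-5L}.
$$
In particular, $\int_0^{t_*}\delta^2dt\ll L$ with high probability.
\end{lemma}

\begin{proof}
Apply \eqref{id} to the pairs $(k-1,t)$ and $(k,t_*)$. This gives
$$
\frac{h_k(t)-g_k(t)}t=C_k(t)\bigl(M_{k-1}(t)-M_k(t_*)\bigr)+C_k(t)\,\frac{Z_k(t_*)-\wt Z_k(t_*)}{t_*}.
$$
The last term has $L^{2L}$-norm $O(\tau L)$. The scalar product of the first term with a unit vector $u$ is $M'(b)+M''(b)$, where
$$
b_k(s)=(1-s/t)_+C_k(t)u,\qquad b_{k+1}(s)=\bigl((1-s/t)_+C_k(s)-(1-s/t_*)I\bigr)C_k(t)u,
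$$
$b_{m+1}=C_mb_m$ for $m>k$, and $b_m=0$ for $m<k$. We have $\|(I-C_k(s))C_k(t)\|\le s/t$. Hence $w_k\le\min\{1,s/t\}$ and $|b_{k+1}|\le2\min\{1,s/t\}$. By \eqref{tel} and \eqref{Q},
$$
Q\ll\tau^2\int_0^{t_*}\min\{1,s/t\}\,\rho_s^2\,\frac{ds}s\ll\tau^2\rho_t^2 .
$$
This bound is non-random, so Lemma~\ref{L22} gives $\|M'(b)\|_{2L}\ll\tau\rho_t\sqrt L$. It remains to use \eqref{net} and \eqref{err}.

If $D_k=I$, It\^o's formula gives
$$
a_k(t)-h_k(t)=\int_0^t\frac{1+s}{1+t}\,(\Gamma_k-G_k)\,dW_k .
$$
The corresponding weight satisfies $w_k\le s/t$ on $[0,t]$, so the same argument applies. The last assertion follows from \eqref{rho} and the inequalities of Minkowski and Markov.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T21}]
Fix $l$ and a unit vector $u$. Then $\ip u{M_l(t_*)}=M'(b)+M''(b)$, where $b_k=(1-s/t_*)u_k$ and $u_k=C_{k-1}\cdots C_{l+1}u$ for $k>l$, and $b_k=0$ otherwise. Put $w=\sum_{k>l}\ip{(I-C_k)u_k}{u_k}$. As in \eqref{tel}, $w\le1-|u_{n+1}|^2$. By the Cauchy--Schwarz inequality and the bound $\sum_k(I-C_k)\le sB^2I$,
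$$
w\le2|u-u_{n+1}|=2\Bigl|\sum_{k>l}(I-C_k)u_k\Bigr|\le2(sB^2w)^{1/2}.
$$
Thus $\sum_kw_k\le\min\{1,4sB^2\}$. Also $w_k'\le w_k/(1+\sigma^2s)$ and $t_*\le\tau^{-2}$. It follows that
$$
\int_0^{t_*}\sum_kw_k'\,\frac{ds}s\ll J .
$$
For $n=1$ this holds because $\int_0^\infty(I-C_1)C_1\,ds/s\le I$.

Now use $|h_k|\le|g_k|+s\delta(s)$ in the first bound of \eqref{Q}. By \eqref{HW}, \eqref{rho} and Lemmas~\ref{L32} and~\ref{L33}, with high probability
$$
Q\ll\tau^2\Bigl(\sum_k\int_0^{t_*}w_k'|g_k|^2\frac{ds}{s^2}+\int_0^{t_*}\delta^2ds+L\Bigr)\ll\tau^2(dJ+L).
$$
By Lemma~\ref{L22}, $\Pb\{|M'(b)|>\sqrt{8qz},\ Q\le q\}\le2e^{-z}$ for all $q,z>0$. Take $z=1+\log n+x\le L$. The variables $\ip u{Z_l(t_*)}/t_*$ and $\ip u{\wt Z_l(t_*)}/t_*$ are normal with variance $O(\tau^2L)$. Combining \eqref{id} and \eqref{err}, and summing the probabilities over $l$, we get
\begin{equation}\label{fin}
\Pb\Bigl\{\max_l|\ip u{S^l-T^l}|>c\,\tau\sqrt{z(dJ+z)}\Bigr\}\le c'e^{-x}.
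\end{equation}
The factor $c'$ is removed by shifting $x$. If $n=1$ or $\sigma\ge\tau$, then $\log n\ll J$, because $B^2\ge n\sigma^2$. The theorem follows in these cases.

In the remaining case, split the sequence into the least possible number $n'$ of consecutive groups, each of which is a single summand or has $\sum\tr D_k\le\tau^2$. Any two adjacent groups have total trace greater than $\tau^2$. Hence $n'\le1+2dB^2/\tau^2$, and $\log n'\ll J+\log d$. Apply \eqref{fin} to the group sums, whose laws belong to $\Ad(\tau)$. Then sample the summands from their conditional distributions given these sums. Consider a group with more than one summand. By \eqref{tay} and Doob's inequality, the maximal modulus of its partial sums in direction $u$ exceeds $2\tau y$ with probability at most $ce^{-y}$. This holds for both $X_k$ and $Y_k$. Taking $y=\log n'+x+c$ completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{T1}--\ref{T4}}\label{s4}

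\begin{proof}[Proof of Theorem~\ref{T1}]
Apply Theorem~\ref{T21} to the points of a net, with $x+2d$ in place of $x$. This gives \eqref{t1a}. In particular, $\Pb\{\Delta>c\tau(dJ+x)\}\le e^{-x}$. Applying it to the coordinate vectors, we get $\Pb\{\Delta_\infty>c\tau\sqrt d\,(J+\log d+x)\}\le e^{-x}$. Integration and Jensen's inequality yield \eqref{t1b}.
\end{proof}

\noindent{\it Beginning of the proof of Theorem~\ref{T2}.} For $J\le d$ the result follows from \eqref{t1a}, so let $J>d$. If $\tau>1$, form groups of $\lceil\tau^2\rceil$ summands. The normalized group sums have covariance $I$ and laws in $\Ad(1)$. By Doob's inequality and a net, all partial sums within groups, including an incomplete last group, are $O(\tau(J+x))$ with probability at least $1-e^{-x}$. After rescaling and appending Gaussian summands, we may therefore assume that
$$
\tau\le1,\qquad n=2^N,\qquad d\ \text{divides}\ N,\qquad2\le N\ll J .
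$$

We shall show that the error of the construction of Section~\ref{s2} is essentially a quadratic function of the Gaussian run. We then cancel most of it by a rearrangement that preserves the law of the Gaussian sums. Write
$$
\gamma(t)=(1+t)^{-1},\qquad\kappa(t)=t\gamma(t),\qquad f_s(t)=(1-t/s)_+ .
$$
Let $A_k$ be the third cumulant form of $\xi_k$. Its norm is at most $\tau$. Put
$$
q_k(t)=A_k(g_k(t),g_k(t))-\E A_k(g_k(t),g_k(t)),
$$
$$
Q_l[f]=-\frac12\sum_{k>l}\int_0^\infty(f\gamma^{k-l})'\,q_k\,dt .
$$
For $0\le f\le1$,
\begin{equation}\label{wts}
\sum_{k>l}|(f\gamma^{k-l})'|\le|f'|/t+f\min\{n^2,t^{-2}\}.
\end{equation}
Apply \eqref{HW} and Lemma~\ref{L32} with $w_k=t^2|(f\gamma^{k-l})'|/2$, and then \eqref{net}. For $p\ge N$ and $s>0$ we obtain
\begin{align}
\bigl\|\max_l|Q_l[f_s]|\,\bigr\|_p&\ll\tau\bigl(\sqrt{pdN}+p\bigr),\label{Qall}\\
\bigl\|\max_l|Q_l[1-f_s]|\,\bigr\|_p&\ll\tau\bigl(\sqrt{pd\log^*(1/s)}+p\bigr).\notag
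\end{align}
If $1/s\ll p^4$, then $\log^*(1/s)\ll\sqrt p$, and hence
\begin{equation}\label{Qfine}
\bigl\|\max_l|Q_l[1-f_s]|\,\bigr\|_p\ll\tau\bigl(d\sqrt p+p\bigr).
\end{equation}

\begin{lemma}\label{L41}
Let $x\ge0$ and $p=N+x$. With probability at least $1-ce^{-x}$,
$$
\max_l\bigl|S^l-T^l-Q_l[1]\bigr|\ll\tau(d\sqrt p+p).
$$
\end{lemma}

\begin{proof}
We use the parameters of Section~\ref{s3}, noting that $p\ll L\ll p$. Let $f=f_{t_*}$. By \eqref{id} and \eqref{Qfine}, it suffices to show that $\max_l|M_l(t_*)-Q_l[f]|\ll\tau L$ with high probability.

Insert the expansion of Lemma~\ref{L31} into $M_l(t_*)$. The terms $H_k$ contribute $O(\tau L)$ with high probability, by Lemma~\ref{L22}, \eqref{Q} and \eqref{rho}. The terms $\mathcal E_k$, and the removal of $\mathbf 1_{\Omega_k}$ from the leading term, are handled as in \eqref{err}. There remains
$$
\sum_{k>l}\int_0^{t_*}f\gamma^{k-l+1}A_k(h_k,dW_k).
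$$
We have $dh_k=\gamma\,dW_k+\gamma(a_k-h_k)\,dt$. By It\^o's formula, this sum differs from $Q_l[f]$ by
$$
-\sum_{k>l}\int_0^{t_*}\Bigl(\tfrac12(f\gamma^{k-l})'\bigl(A_k(h_k,h_k)-A_k(g_k,g_k)\bigr)+f\gamma^{k-l+1}A_k(h_k,a_k-h_k)\Bigr)dt .
$$
By \eqref{wts}, the norm of this expression is at most
$$
c\,\tau\int_0^{t_*}\delta(t)\max_k|g_k(t)|\,\frac{dt}t+c\,\tau\int_0^{t_*}\delta(t)^2dt .
$$
Lemma~\ref{L33} bounds the second term. In the first, $\|\max_k|g_k(t)|\,\|_{2L}\ll\sqrt{tL}$. So the part involving $\delta'$ has $L^L$-norm $\ll\tau^2\int_0^{t_*}\rho_t^2\sqrt{L/t}\,dt\ll\tau L$, and the part involving $\delta''$ has mean $O(\tau e^{-5L})$.
\end{proof}

Let $Y=(Y_1,\dots,Y_n)$. Colons denote Wick products with respect to $Y$; see Janson (1997). Put
$$
\Psi=\frac16\sum_k\wick{A_k(Y_k,Y_k,Y_k)}.
$$
We say that a vector field $v=(v_1,\dots,v_n)$ \emph{represents} a function $\Psi_0$ of $Y$ if $\E\Psi_0F(Y)=\E\ip v{\nabla F(Y)}$ for all smooth $F$ such that $F$ and $\nabla F$ grow at most polynomially.

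\begin{lemma}\label{L42}
The function $\Psi$ is represented by a field $v$ whose tail sums $e_l=\sum_{k>l}v_k$ satisfy
$$
\bigl\|\max_l|e_l|\,\bigr\|_p\ll\tau(d\sqrt p+p),\qquad p\ge N .
$$
\end{lemma}

\begin{proof}
Let $E_j$ denote averaging over the dyadic blocks of \emph{level} $j$, that is, of length $2^{N-j}$. Put $Y^j=E_jY$ and $P_j=E_j-E_{j-1}$. For sequences $a,b,b'$, write $A(a,b,b')=\sum_kA_k(a_k,b_k,b'_k)$ and $A(a,b)=(A_k(a_k,b_k))_k$. For linear maps $L_1,L_2,L_3$, Gaussian integration by parts shows that
$$
L_3^*\,\wick{A(L_1Y,L_2Y)}\quad\text{represents}\quad\wick{A(L_1Y,L_2Y,L_3Y)}.
$$
If $L_3E_j=0$, this integration by parts leaves $Y^j$ fixed. In that case the forms and the maps may depend, boundedly and measurably, on $Y^j$. The Wick products are then formed for frozen values of these coefficients.

\emph{The field.} Start with $\frac16E_0\wick{A(Y^0,Y^0)}$, which represents $\frac16\wick{A(Y^0,Y^0,Y^0)}$. Then proceed in stages $i=0,\dots,N/d-1$. At stage $i$ put $j_0=id$ and $j_1=j_0+d$. Let $e^i_l$ be the tail sums of the field built before this stage. They will depend only on $Y^{j_0}$ and be affine in $l$ on each block of level $j_0$, including its left endpoint.

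Let $w=\{a+1,\dots,a+2^{N-j_0}\}$ be such a block, and restrict all sequences to $w$. Choose a unit vector $u$ with $e^i_a=|e^i_a|\,u$. Put $\pi=uu^\top$ and $\pi'=I-\pi$. Write $A=A'+A''$, where $A''$ is the symmetric form with $A''(b,b,b)=3A(\pi b,\pi'b,\pi'b)$. Then $A_k'$ has norm at most $4\tau$, and $A_k'(u,\pi'b,\pi'b')=0$. Add the following field on $w$:
\begin{equation}\label{field}
\begin{split}
v^w=\sum_{j=j_0+1}^{j_1}P_j\Bigl(&\tfrac16\wick{A'(Y^j,Y^j)+A'(Y^j,Y^{j-1})+A'(Y^{j-1},Y^{j-1})}\\
&+\tfrac12\pi'\wick{A\bigl(\pi Y^{j_1},\pi'(Y^j+Y^{j-1})\bigr)}+\tfrac12\pi\wick{A(\pi'Y^{j_0},\pi'Y^{j_0})}\Bigr).
\end{split}
\end{equation}
By telescoping, the first line represents the increment of $\frac16\wick{A'(Y^j,Y^j,Y^j)}$ from $j_0$ to $j_1$. The second line represents the same increment for $A''$. So the total field represents $\Psi$. The field $v^w$ has zero sum, depends only on $Y^{j_1}$, and is constant on blocks of level $j_1$. Thus the stated properties of $e^i$ pass to $e^{i+1}$.

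\emph{One stage.} Put $z_w(l)=\sum_{k>l}v^w_k$. Fix $l\in w$ and a unit vector $u'$. Then $\ip{u'}{z_w(l)}=\wick{\beta(Y,Y)}$ for a bilinear form $\beta=\sum_j\beta_j$, with one term for each $j$ in \eqref{field}. Let $I_j$ be the block of level $j-1$ containing $l$. The sequence $P_j\mathbf 1_{\{k>l\}}$ is supported in $I_j$ and bounded by $1$. With $\alpha_j(b)=|I_j|^{-1/2}\sum_{k\in I_j}|b_k|$, we therefore have
$$
|\beta_j(b,b')|\ll\tau\bigl(\alpha_j(b)\alpha_j(b')+2^{j_0-j}\alpha_{j_0+1}(b)\alpha_{j_0+1}(b')\bigr).
$$
The normalized indicators of the $I_j$ have Gram matrix $(2^{-|j-j'|/2})$, which has bounded norm. So $\sum_j\alpha_j(b)^2\ll|b|^2$ and $\|\beta\|\ll\tau$.

In every term of $\beta_j$, one argument enters only through at most two averages. Hence $\beta$ has rank $O(d^2)$. For $u'=u$ the rank is only $O(d)$. Indeed, the terms with $A'$ then have rank $O(1)$ for each $j$, because $A'_k(u,\pi'b,\pi'b')=0$. The terms beginning with $\pi'$ vanish. The remaining terms all depend on the single average $Y^{j_0}$.

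Let $x_w=|w|^{-1/2}\sum_{k\in w}Y_k$. Condition on $Y^{j_0}$, and apply \eqref{HW} to $Y-Y^{j_0}$. With conditional probability at least $1-ce^{-s}$,
$$
|\wick{\beta(Y,Y)}|\ll\tau\bigl(\sqrt{s\operatorname{rank}\beta}+s+|x_w|^2+d\bigr).
$$
The function $z_w$ is piecewise affine with $2^d$ pieces. Take a union bound over their endpoints and over a net of vectors $u'$. We find a variable $\nu_w\ge0$, depending only on $Y^{j_1}$, such that $\E(e^{\nu_w/2}\,|\,Y^{j_0})\le c$ and
\begin{equation}\label{stage}
\max_{l\in w}|\ip u{z_w(l)}|\ll\tau m_w,\qquad\max_{l\in w}|z_w(l)|\ll\tau\bigl(d\sqrt{m_w}+m_w\bigr),
\end{equation}
where $m_w=d+|x_w|^2+\nu_w$.

\emph{Summation of the stages.} Fix $l\ge1$, and let $w_i$ be the block of level $id$ containing $l$. Put $m=\sum_im_{w_i}$. There are $N/d$ stages, and the covariance matrix of $(x_{w_i})_i$ has bounded norm. Hence $\|m\|_p\ll N+p\ll p$.

Let $\zeta_i=\max_{w_i}|z_{w_i}|$ and $\zeta_{-1}=|e^0_0|$. Since $\zeta_{-1}\ll\tau m_{w_0}$, \eqref{stage} gives $\sum_i\zeta_i^2\ll\tau^2(d^2m+m^2)$. Let $o_i$ be the norm of the increment of the affine function $e^i$ over $w_i$. Then $o_0=\zeta_{-1}$ and $o_i\le2\zeta_{i-1}+o_{i-1}/2$. Therefore $\sum_io_i^2\ll\sum_i\zeta_i^2$. By \eqref{stage} and the choice of $u$,
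$$
|e^{i+1}_l|^2-|e^i_l|^2\le c\,\tau m_{w_i}\bigl(|e^i_l|+o_i\bigr)+2o_i\zeta_i+\zeta_i^2 .
$$
Summing, we see that $e^*=\max_i|e^i_l|$ satisfies $(e^*)^2\ll\tau me^*+\tau^2(d^2m+m^2)$. Thus $|e_l|\ll\tau(d\sqrt m+m)$. Also $|e_0|=\zeta_{-1}$. The maximum over $l$ increases the $L^p$-bound by a factor of at most $(n+1)^{1/p}\le3$.
\end{proof}

\begin{lemma}\label{L43}
On an extension of the probability space there is a sequence $(\widehat T^l)$, distributed as $(T^l)$, such that
$$
\bigl\|\max_l|T^l+Q_l[1]-\widehat T^l|\,\bigr\|_p\ll\tau(d\sqrt p+p)\qquad\text{for all }p\ge N .
$$
\end{lemma}

\begin{proof}
Put $t_1=\tau^{-2}N^{-4}$, $Q^\circ_l=Q_l[f_{t_1}]$ and $Q^\bullet_l=Q_l[1-f_{t_1}]$. Consider the finite-dimensional vector $\Phi=(T^l,Q^\circ_l)_l$. For a centered linear functional $\zeta$ of the Gaussian run, define
$$
\partial_1\zeta=\frac12\sum_k\int_0^\infty\Bigl\langle q_k(t),\frac d{dt}\E\zeta g_k(t)\Bigr\rangle dt,\qquad\partial_2\zeta=\sum_k\ip{v_k}{\E\zeta Y_k}.
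$$
Extend $\partial_1$ and $\partial_2$ to $Q_l^\circ$ by the product rule. For smooth compactly supported $F$,
\begin{equation}\label{two}
\E\ip{\nabla F(\Phi)}{\partial_1\Phi}=\E\Psi F(\Phi)=\E\ip{\nabla F(\Phi)}{\partial_2\Phi}.
\end{equation}
Indeed, $g_k(\infty)=Y_k$, so It\^o's formula gives $\Psi=\frac12\sum_k\int_0^\infty\ip{q_k}{dg_k}$. The first equality is thus the duality between It\^o integrals and the Malliavin derivative. The second is Lemma~\ref{L42}, applied for fixed $\wt Z_0$ and $\wt V_k$.

The coefficient of $Y_m$ in $g_k(t)$ is $\kappa(t)\gamma(t)^{k-m}$ for $m\le k$, and zero otherwise. It follows that
$$
\partial_1T^l=Q_l[1],\qquad\partial_2T^l=e_l,\qquad|\partial_2g_m(s)|\le2\kappa(s)\max_l|e_l|,
$$
the last by summation by parts. By \eqref{cov},
$$
\sum_k\Bigl\|\frac d{dt}\E g_k(t)g_m(s)^\top\Bigr\|\le\frac{2\gamma(t)^2}{\kappa(t)}\mathbf 1_{\{t<s\}}+\kappa(s)\min\{n^2,t^{-2}\}.
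$$
Since $\|q_k(t)\|_{2p}\ll\tau p\kappa(t)$, we get $\|\partial_ig_m(s)\|_{2p}\ll\tau pN\kappa(s)$ for $i=1,2$. Together with \eqref{wts} and $\|g_k(t)\|_{2p}\ll\sqrt{tp}$, this gives
\begin{equation}\label{dQ}
\bigl\|\max_l|\partial_iQ^\circ_l|\,\bigr\|_p\ll\int_0^{t_1}\tau\sqrt{tp}\cdot\tau pNt\,\frac{dt}{t^2}\ll\frac{\tau p^{3/2}}N .
\end{equation}

Let $b(\Phi)=\E(\partial_1\Phi-\partial_2\Phi\,|\,\Phi)$. By \eqref{two}, the law of $\Phi$ is a stationary solution of the continuity equation with the square integrable velocity $b$. We apply the superposition principle (Ambrosio, Gigli and Savar\'e (2008), Theorem~8.2.1). It provides an absolutely continuous process $\Phi(\vartheta)$, $0\le\vartheta\le1$, such that $\Phi'(\vartheta)=b(\Phi(\vartheta))$ a.e.\ and each $\Phi(\vartheta)$ has the law of $\Phi$. By gluing, we may take $\Phi(0)=\Phi$.

Write $\Phi(\vartheta)=(T^l(\vartheta),Q_l^\circ(\vartheta))_l$ and put $\widehat T^l=T^l(1)$. With $r_l(\Phi)=\E(e_l-Q_l^\bullet\,|\,\Phi)$, we have
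$$
T^l+Q_l[1]-\widehat T^l=Q^\bullet_l+\int_0^1r_l(\Phi(\vartheta))\,d\vartheta+\int_0^1\bigl(Q^\circ_l(0)-Q^\circ_l(\vartheta)\bigr)d\vartheta .
$$
The first two terms satisfy the required bound by \eqref{Qfine}, Lemma~\ref{L42} and Jensen's inequality. The maximum over $l$ of the third term has $L^p$-norm $O(\tau p)$. For $p\le N^2$ this follows from \eqref{dQ} and Jensen's inequality, and for $p>N^2$ from \eqref{Qall}, since $d\le N$.
\end{proof}

\noindent{\it End of the proof of Theorem~\ref{T2}.} Take the differences $\widehat T^{k-1}-\widehat T^k$ as the Gaussian summands. Apply Lemmas~\ref{L41} and~\ref{L43} with $p=N+x$, use Markov's inequality, and shift $x$ by a constant. \hfill$\square$

\begin{proof}[Proof of Theorem~\ref{T3}]
We give one example for each term of the bound. For $d\le2$ the first example suffices. Put $\e=c_5\tau$ with $c_5$ small. Suppose that a centered law has covariance $I$, and that $\varphi$ is analytic with $|\varphi(z)|\ll|z|^2$ for $|z|\le c/\e$. Then the law belongs to $\Ad(\tau)$, by Cauchy's inequalities.

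\emph{The term $\tau\log n$.} Here we only need $\tau\le1$. Let the first coordinate of $\xi$ be
\begin{equation}\label{ex1}
\bigl(\eta+\e(\eta^2-1)\bigr)\big/\sqrt{1+2\e^2},
\end{equation}
where $\eta$ is standard normal. Let the other coordinates be independent standard normal variables. The explicit Laplace transform satisfies the above criterion. Let $M$ be the maximum of $n$ independent standard normal variables. Comparing the expected maxima of the first coordinates of the $X_k$ and of the $Y_k$, we get, for $n\ge n_0$,
$$
2\,\E\Delta\ge\frac{\E M+\e(\E M^2-1)}{\sqrt{1+2\e^2}}-\E M\ge c\,\e\log n .
$$

\emph{The term $\tau d\sqrt{\log n}$.} Let $m=\lfloor d/3\rfloor\ge1$. There is a trilinear form $A$ on $\mathbf R^m$ with coefficients $\pm m^{-1/2}$ and norm $O(1)$. Indeed, random signs have this property with positive probability, by Hoeffding's inequality and a net. Let $\eta,\eta'$ be independent standard Gaussian vectors in $\mathbf R^m$, and put
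$$
\xi=\bigl(\eta,\ \eta',\ \e A(\eta,\eta',\cdot)+\eta''\bigr).
$$
Here $\eta''$ is an independent centered Gaussian vector chosen so that $\cov\xi=I$. This is possible because $\e^2m$ is small. If $3m<d$, append independent standard normal coordinates.

Let $\beta_w$ be the symmetric matrix with $\ip{\beta_w(\eta,\eta')}{(\eta,\eta')}=2\e A(\eta,\eta',w)$. Then $\|\beta_w\|\ll\e|w|$, $\|\beta_w\|_{\rm HS}\ll|w|$ and $\tr\beta_w=0$. Apart from the Gaussian terms,
$$
\varphi(z,w)=-\tfrac12\log\det(I-\beta_w)+\tfrac12\,z\cdot(I-\beta_w)^{-1}z,\qquad z\in\mathbf C^{2m},\ w\in\mathbf C^m .
$$
So the criterion applies.

Let $P$ be the cubic polynomial obtained by applying $A$ to the three groups of $m$ coordinates. Let $\Lambda$ be the set of powers of two in $[\sqrt n,n/2]$, and let $K=|\Lambda|$, which is of order $\log n$. For a path $s=(s_0,\dots,s_n)$ put
$$
f(s)=\frac1n\sum_{\ell\in\Lambda}\frac1\ell\sum_{a=0}^{n-\ell}P(s_{a+\ell}-s_a).
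$$
Let $S$ and $T$ be the paths of partial sums in any construction, and assume that $\delta=\|\Delta\|_3<\infty$. Since $\E P(S_\ell)=\ell\e m^2$ and $\E P(T_\ell)=0$,
$$
\E f(S)-\E f(T)\ge K\e m^2/2 .
$$

For increments $U,U'$ of $T$ over nested intervals of lengths $\ell\le\ell'$, we have $\E\ip{\nabla P(U)}{\nabla P(U')}=3m^2\ell^2$. The gradient of $f$ with respect to $s_l$ consists of two sums over $\ell\in\Lambda$, each involving nested intervals with endpoint $l$. Its squared $L^2$-norm at $T$ is therefore at most
$$
c\,n^{-2}m^2\sum_{\ell\le\ell'}\ell/\ell'\ll n^{-2}d^2K .
$$
Expanding $f$ about $T$ and using H\"older's inequality, we obtain
$$
K\tau d^2\ll d\sqrt K\,\delta+\sqrt d\,n^{-1/4}\delta^2+n^{-1/2}\delta^3 .
$$
If $\delta\le\lambda\tau d\sqrt K$ with $\lambda\le1$, the right-hand side is $O(\lambda K\tau d^2)$, because $\tau^2d\le1$. This is impossible for small $\lambda$. Hence $\delta\ge c\,\tau d\sqrt{\log n}$.
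\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
Cut the sequence at the indices $2^{2^s}$, $s\ge1$, as G\"otze and Zaitsev (2014) do. Apply Theorem~\ref{T2} independently to each piece, with $x=2^s$ for the $s$-th piece. By the Borel--Cantelli lemma, a.s.\ the error on the $s$-th piece is at most $c\tau(d\,2^{s/2}+2^s)$ for all large $s$. So for $2^{2^{s-1}}<n\le2^{2^s}$ the total error is at most $c\tau2^s+o(2^s)$. This proves \eqref{t4}.

For the law \eqref{ex1}, the Borel--Cantelli lemmas give $\limsup|X_n|/\log n\ge c\tau$ and $Y_n=o(\log n)$ a.s. Since $X_n-Y_n$ is the difference of two consecutive errors, the lower bound follows.
\end{proof}

\section*{References}
\begin{enumerate}
\item Ambrosio, L., Gigli, N., Savar\'e, G. (2008). {\it Gradient flows in metric spaces and in the space of probability measures}, 2nd ed., Basel: Birkh\"auser.
\item Bansal, N., Dadush, D., Garg, S. (2019). An algorithm for Koml\'os conjecture matching Banaszczyk's bound, {\it SIAM J. Comput.}, {\bf 48}, 534--553.
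\item B\'artfai, P. (1966). Die Bestimmung der zu einem wiederkehrenden Prozess geh\"orenden Verteilungsfunktion aus den mit Fehlern behafteten Daten einer einzigen Realisation, {\it Studia Sci. Math. Hungar.}, {\bf 1}, 161--168.
\item Davie, A. M. (2014). KMT theory applied to approximations of SDE, In: {\it Stochastic Analysis and Applications 2014}, pp. 185--201, Cham: Springer.
\item Einmahl, U. (1989). Extensions of results of Koml\'os, Major and Tusn\'ady to the multivariate case, {\it J. Multivar. Anal.}, {\bf 28}, 20--68.
\item El Alaoui, A., Montanari, A. (2022). An information-theoretic view of stochastic localization, {\it IEEE Trans. Inform. Theory}, {\bf 68}, 7423--7426.
\item Eldan, R. (2013). Thin shell implies spectral gap up to polylog via a stochastic localization scheme, {\it Geom. Funct. Anal.}, {\bf 23}, 532--569.
\item Eldan, R., Mikulincer, D., Zhai, A. (2020). The CLT in high dimensions: quantitative bounds via martingale embedding, {\it Ann. Probab.}, {\bf 48}, 2494--2524.
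\item G\"otze, F., Zaitsev, A. Yu. (2014). Multidimensional Hungarian construction for vectors with almost Gaussian smooth distributions, arXiv:1402.1420 (first version: Preprint 97-071, SFB 343, Bielefeld, 1997).
\item Helffer, B., Sj\"ostrand, J. (1994). On the correlation for Kac-like models in the convex case, {\it J. Statist. Phys.}, {\bf 74}, 349--409.
\item Janson, S. (1997). {\it Gaussian Hilbert spaces}, Cambridge University Press.
\item Koml\'os, J., Major, P., Tusn\'ady, G. (1975--76). An approximation of partial sums of independent RV's and the sample DF. I, II, {\it Z. Wahrsch. verw. Geb.}, {\bf 32}, 111--131; {\bf 34}, 33--58.
\item Lyons, T. J., Zheng, W. (1988). A crossing estimate for the canonical process on a Dirichlet space and a tightness result, {\it Ast\'erisque}, {\bf 157--158}, 249--271.
\item Mies, F., Steland, A. (2023). Sequential Gaussian approximation for nonstationary time series in high dimensions, {\it Bernoulli}, {\bf 29}; arXiv:2203.03237.
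\item Sakhanenko, A. I. (1984). Rate of convergence in the invariance principle for variables with exponential moments that are not identically distributed, {\it Trudy Inst. Mat. SO AN SSSR}, {\bf 3}, 4--49 (in Russian).
\item Zaitsev, A. Yu. (1986). Estimates of the L\'evy--Prokhorov distance in the multivariate central limit theorem for random variables with finite exponential moments, {\it Theory Probab. Appl.}, {\bf 31}, 203--220.
\item Zaitsev, A. Yu. (1998). Multidimensional version of the results of Koml\'os, Major and Tusn\'ady for vectors with finite exponential moments, {\it ESAIM Probab. Statist.}, {\bf 2}, 41--108.
\item Zaitsev, A. Yu. (2000--01). Multidimensional version of a result of Sakhanenko in the invariance principle for vectors with finite exponential moments. I--III, {\it Theory Probab. Appl.}, {\bf 45} and {\bf 46}.
\item Zaitsev, A. Yu. (2002). Estimates for the strong approximation in multidimensional central limit theorem, In: {\it Proc. ICM Beijing}, Vol. III, pp. 107--116; arXiv:math/0304373.
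\item Zaitsev, A. Yu. (2025). Estimates of transport distance in the central limit theorem, arXiv:2511.02033.
\end{enumerate}

\end{document}
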